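# Positive Curvature, Uniform Pinching, and Weighted Circle Quotients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a family $M_k(a,b,c)$ of closed simply connected 7-manifolds of positive sectional curvature, depending on four integers. They are weighted circle quotients of an 8-manifold which fibers over the Grove–Wilking–Ziller manifold $Q_k$. Their metrics are obtained from those recently found on $Q_k$ by Ge, Qian and Tuschmann, and for each $k$ they have a common pinching constant. We determine exactly which weights give a smooth quotient, and we compute the cohomology, the first Pontryagin class and the fourth homotopy group. For every $k\not\equiv1,10\pmod{12}$ we obtain infinitely many homotopy types containing neither an Eschenburg space nor any $Q_m$. To our knowledge these are the first infinite families of simply connected homotopy types with uniformly pinched positive curvature other than those of Eschenburg and Bazaikin spaces.

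## Introduction

In 1975 Aloff and Wallach found infinitely many homotopy types of closed simply connected 7-manifolds of positive sectional curvature [AW]. Eschenburg enlarged their family by letting a circle act on $SU(3)$ from both sides [E1], and Bazaikin later obtained 13-dimensional analogues as circle quotients of $SU(5)/Sp(2)$ [Ba]. Both families contain infinite subfamilies which are *uniformly pinched*, that is, whose members have metrics with $\delta\le\sec\le1$ for a single $\delta>0$ (see [P]).

Circle quotients appear here for a reason. In a fixed dimension there are only finitely many $\delta$-pinched simply connected manifolds with $b_2=0$ [FR, PT]. Petrunin and Tuschmann showed moreover that all $\delta$-pinched simply connected manifolds of that dimension are free torus quotients of finitely many manifolds [PT]. This leaves the problem of whether there is any uniformly pinched infinite family of simply connected homotopy types besides the two coming from $SU(3)$ and $SU(5)/Sp(2)$.

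Many new positively curved manifolds have been found recently. Among them are $S^2\times S^2$ [BH], $S^2\times S^3$ [GFL], all homotopy 7-spheres [HLY], and $S^2\times S^3\times S^2$ [LX]. There are also collapsing uniformly pinched metrics on the single manifold $S^2\times S^3$ [GJQT].

Closest to our problem are the cohomogeneity one 7-manifolds $P_k$ and $Q_k$ of Grove, Wilking and Ziller [GWZ]. Positive curvature on $P_2$ was established in [D, GVZ], and Ge, Qian and Tuschmann have now established it on all $P_k$ and $Q_k$ [GQT]. However, the pinching constants of the $P_k$ necessarily tend to zero, and no common constant is known for the $Q_k$.

We show that a single $Q_k$ already gives rise to an infinite uniformly pinched family. The simply connected circle bundle $Y_k$ over $Q_k$ carries an action of $S^3\times S^3\times S^1$. Dividing $Y_k$ by the circle $(z^a,z^b,z^c)$ instead of the fiber, we get

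$$
Q_k=M_k(0,0,1)\ \longleftarrow\ Y_k\ \longrightarrow\ M_k(a,b,c).\tag{0.1}
$$

Throughout, $k\ge1$, and **$p$ denotes the odd one and $q$ the even one of the integers $k$ and $k+1$.** In Sections 1–3 we prove

**Theorem A:** *The circle with weights $(a,b,c)\in\mathbb Z^3$ acts freely on $Y_k$ if and only if*

$$
b+c\ \text{ is odd},\qquad \gcd(a\pm c,\,b\pm c)=1,\qquad \gcd(c,\,qa\pm pb)=1\tag{0.2}
$$

*for all choices of signs. The quotient $M_k(a,b,c)$ is then a closed simply connected 7-manifold. There are constants $\varepsilon_k,\delta_k>0$ such that, if in addition $|a|,|b|\le\varepsilon_k|c|$, then $M_k(a,b,c)$ has a metric with $\delta_k\le\sec\le1$ whose isometry group contains a 2-torus.*

Sections 4 and 5 contain the computation of the invariants.

**Theorem B:** *Let $(a,b,c)$ satisfy (0.2) and let $M=M_k(a,b,c)$. Choose integers $\lambda,\mu$ with $\lambda p^2+\mu q^2=1$, and put*

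$$
r=|q^2(a^2-c^2)-p^2(b^2-c^2)|,\qquad e=\lambda(a^2-c^2)+\mu(b^2-c^2),\qquad s=8ce.
$$

*Then $r$ is odd and the following hold.*

(i) *$H^2(M;\mathbb Z)=\mathbb Z x$, $H^3(M;\mathbb Z)=0$, and $H^4(M;\mathbb Z)\cong\mathbb Z_r$ is generated by $x^2$.*

(ii) *$p_1(M)=4(a^2+b^2+4c^2+e)\,x^2$.*

(iii) *If two such manifolds, possibly with different $k$, are homotopy equivalent, then they have the same $r$, and their values of $s$ agree modulo $r$ up to sign.*

(iv) *$\pi_4(M)\cong\mathbb Z_2$ if $k\equiv0,3\pmod4$, and $\pi_4(M)=0$ otherwise.*

As far as we know, the only simply connected 7-manifolds with $b_2=1$ previously shown to have positive curvature are Eschenburg spaces, which include the Aloff–Wallach spaces, and the $Q_m$. Comparing invariants gives

**Theorem C:** *For every $k\not\equiv1,10\pmod{12}$, the $\delta_k$-pinched manifolds of Theorem A contain an infinite sequence of distinct homotopy types, none of which is that of an Eschenburg space or of a manifold $Q_m$. The sequences can be chosen so that any two of them have only finitely many homotopy types in common.*

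The simplest such sequence is $M_2(1,0,c)$, with $c$ large and prime to $6$. It has $H^4\cong\mathbb Z_{5c^2+4}$ and $p_1=-8x^2$.

The analytic input to this paper is the existence theorem of [GQT], quoted below as Theorem 1.2. Passing from one positively curved circle quotient to nearby ones by continuity is an idea which goes back to Eschenburg [E1]. It appears also in [P], and we use it in the form given in [GJQT]. What we add is the family of free actions on $Y_k$, the topology of the quotients, and the proof that they are new.

## 1. A Circle Bundle over $Q_k$

Let $S^3$ be the group of unit quaternions, with imaginary units $\mathbf i,\mathbf j,\mathbf k$, and let $\mathbb T=\{e^{\mathbf i\theta}\}$. Suppose that $H\subset K_\pm\subset G$ are compact Lie groups, and that $K_\pm$ acts orthogonally on $D^2$, transitively on the boundary, with isotropy group $H$ there. Then

$$
G\times_{K_-}D^2\ \cup_{G/H}\ G\times_{K_+}D^2
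$$

is a closed $G$-manifold of cohomogeneity one. It is determined up to equivariant diffeomorphism by these groups, and its isotropy groups are the conjugates of $H$ and $K_\pm$.

Up to interchanging the two factors, the manifold $Q_k$ of [GWZ] is the one defined by the following subgroups of $S^3\times S^3$:

$$
\bar H=\{(\pm1,\pm1),(\pm\mathbf i,\pm\mathbf i)\},\qquad
\bar K_-=\{(e^{\mathbf i\theta},e^{\mathbf i\theta})\}\cdot\bar H,\qquad
\bar K_+=\{(e^{\mathbf jp\theta},e^{\mathbf jq\theta})\}\cdot\bar H.\tag{1.1}
$$

The signs in $\bar H$ are independent.

**Theorem 1.2** ([GQT, Theorem 1.1])**:** *For every $k\ge1$, the manifold $Q_k$ has a smooth $S^3\times S^3$-invariant metric of positive sectional curvature.*

We now lift (1.1) to $G=S^3\times S^3\times\mathbb T$. Put $\gamma(\theta)=(e^{\mathbf jp\theta},e^{\mathbf jq\theta},1)$, let $C$ be the image of $\gamma$, and set

$$
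H=\{(\pm u,u,u):u\in\mathbb T,\ u^4=1\},\qquad K_-=\{(\pm u,u,u):u\in\mathbb T\},\qquad K_+=C\cdot H.\tag{1.3}
$$

The elements of $H$ with $u=\pm1$ are central, and those with $u=\pm\mathbf i$ conjugate $\gamma(\theta)$ to $\gamma(-\theta)$. Hence $K_+$ is a group. The intersection $C\cap H$ has order two and is generated by $\gamma(\pi)=(-1,1,1)$. It follows that

$$
K_+=\{(e^{\mathbf jp\theta}u,\ e^{\mathbf jq\theta}u,\ u):\theta\in\mathbb R,\ u\in\mathbb T,\ u^4=1\},\qquad K_+/C\cong\mathbb Z_4.\tag{1.4}
$$

Let $K_-$ act on $D^2\subset\mathbb C$ by multiplication by $u^4$. For $K_+$, let $\gamma(\theta)$ act by rotation through $2\theta$. Let an element of $H$ act trivially if $u=\pm1$, and by complex conjugation if $u=\pm\mathbf i$. For both groups the isotropy group of $1\in\partial D^2$ is $H$.

**Definition 1.5:** *$Y_k$ is the 8-dimensional cohomogeneity one $G$-manifold defined by (1.3).*

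**Lemma 1.6:** *The center of $G$ meets each of $K_-$ and $K_+$ in the subgroup $\{(\pm u,u,u):u=\pm1\}$ of $H$.*

**Proof:** This is clear for $K_-$. Consider a central element of the form (1.4). If $u=\pm\mathbf i$ its first entry is purely imaginary, so we must have $u=\pm1$. Then $e^{\mathbf jp\theta}$ and $e^{\mathbf jq\theta}$ are real. Since $\gcd(p,q)=1$, this gives $\theta\in\pi\mathbb Z$. ∎

**Lemma 1.7:** *The circle $Z=1\times1\times\mathbb T$ acts freely on $Y_k$, and $Y_k/Z$ is equivariantly diffeomorphic to $Q_k$. Moreover, $Y_k$ is simply connected.*

**Proof:** By Lemma 1.6 the central subgroup $Z$ meets $K_\pm$ trivially, so it acts freely. The projection $G\to G/Z$ maps the groups (1.3) isomorphically onto the groups (1.1). This identifies the quotient.

The singular orbits have codimension two, so $\pi_1(G/H)\to\pi_1(Y_k)$ is onto. The group $\pi_1(G/H)$ is the inverse image of $H$ in the universal cover $S^3\times S^3\times\mathbb R$ of $G$. It is generated by $(\mathbf i,\mathbf i,\pi/2)$ and $(-1,1,0)$. These two elements are represented by the circles $K_-/H$ and $K_+/H$, each of which bounds a normal disc in $Y_k$. ∎

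## 2. Free Circle Actions on $Y_k$

For $(a,b,c)\in\mathbb Z^3$ let $\mathbb T$ act on $Y_k$ through the homomorphism

$$
\rho(z)=(z^a,z^b,z^c)\in G.\tag{2.1}
$$

An element $z$ has a fixed point if and only if $\rho(z)$ is conjugate to an element of $K_-$ or $K_+$. We use repeatedly that two unit quaternions are conjugate exactly when their real parts agree. In particular, $z,z'\in\mathbb T$ are conjugate in $S^3$ exactly when $z'=z^{\pm1}$.

**Lemma 2.2:** *No $\rho(z)$ with $z\ne1$ is conjugate into $K_-$ if and only if $b+c$ is odd and $\gcd(a\pm c,b\pm c)=1$ for all four choices of signs.*

**Proof:** If $\rho(z)$ is conjugate to $(\pm u,u,u)$, then $u=z^c$. So $\rho(z)$ is conjugate into $K_-$ exactly when $z^a=\pm z^{\sigma c}$ and $z^b=z^{\sigma'c}$ for some signs $\sigma,\sigma'$. Equivalently,

$$
z^{2(a-\sigma c)}=z^{b-\sigma'c}=1.
$$

These equations force $z=1$ if and only if $\gcd\bigl(2(a-\sigma c),\,b-\sigma'c\bigr)=1$. ∎

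**Lemma 2.3:** *No $\rho(z)$ with $z\ne1$ is conjugate into $C$ if and only if $\gcd(c,qa\pm pb)=1$ for both signs.*

**Proof:** The element $\rho(z)$ is conjugate into $C$ exactly when $z^c=1$ and $(z^a,z^b)=(v^p,v^{\sigma q})$ for some $v\in\mathbb T$ and some sign $\sigma$. Since $\gcd(p,q)=1$, the circle $\{(v^p,v^{\sigma q})\}$ is the kernel of the character $(z_1,z_2)\mapsto z_1^qz_2^{-\sigma p}$. So the condition on $z$ reads $z^c=z^{qa-\sigma pb}=1$. ∎

**Definition 2.4:** *A triple $(a,b,c)$ satisfying (0.2) is called* admissible.

**Theorem 2.5:** *The action (2.1) is free if and only if $(a,b,c)$ is admissible. In that case $M_k(a,b,c)=Y_k/\rho(\mathbb T)$ is a closed simply connected 7-manifold.*

**Proof:** Necessity follows from Lemmas 2.2 and 2.3.

Conversely, let the triple be admissible and suppose that some $z\neq1$ has a fixed point. By Lemma 2.2, $\rho(z)$ is conjugate into $K_+$. By (1.4), $\rho(z^4)$ is then conjugate into $C$, so $z^4=1$ by Lemma 2.3. Hence $-1$ is a power of $z$, and the central element $\rho(-1)$ lies in $K_+$. By Lemma 1.6 it also lies in $K_-$, which contradicts Lemma 2.2.

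The quotient is simply connected by Lemma 1.7 and the homotopy sequence of the circle bundle. ∎

For example, $(1,0,c)$ is admissible when $\gcd(c,q)=1$, and $(0,1,c)$ is admissible when $c$ is even and $\gcd(c,p)=1$. All three weights can in fact be varied.

**Proposition 2.6:** *Suppose that $a\ne\pm b$, $qa\ne\pm pb$ and $3\mid ab$. Then $(a,b,c)$ is admissible for all $c$ in an infinite arithmetic progression of integers prime to $3$.*

**Proof:** A prime dividing one of the greatest common divisors in (0.2) divides the nonzero integer $N=6(a^2-b^2)(q^2a^2-p^2b^2)$. By the Chinese remainder theorem we may require

$$
c\equiv b+1\pmod 2,\qquad c\equiv1\pmod3,\qquad c\not\equiv0,\pm a\pmod\ell
$$

for every prime $\ell\ge5$ dividing $N$. These primes then divide neither $c$ nor $a\pm c$. The prime $3$ does not divide $c$, and since it divides $a$ or $b$, it cannot divide both $a\pm c$ and $b\pm c$. Finally, $b\pm c$ is odd, and if $c$ is even then $b$ and $qa\pm pb$ are odd. ∎

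## 3. Curvature of the Quotients

Fix $k$ and a metric $g$ as in Theorem 1.2, scaled so that $0<\delta_0\le\sec_g\le1$. The group $G$ acts by automorphisms of the principal $Z$-bundle $\pi:Y_k\to Q_k$. By averaging we find a $G$-invariant connection form $\vartheta$. The metric

$$
\hat g=\pi^*g+\vartheta\otimes\vartheta\tag{3.1}
$$

is $G$-invariant and makes $\pi$ a Riemannian submersion. It induces a metric on every $M_k(a,b,c)$. The following is the continuity argument mentioned in the introduction; compare [GJQT, Section 2].

**Lemma 3.2:** *For every $\kappa>0$ there is an $\varepsilon>0$ with the following property. If $(a,b,c)$ is admissible and $|a|,|b|\le\varepsilon|c|$, then the induced metric on $M_k(a,b,c)$ satisfies $\delta_0-\kappa<\sec<1+\kappa$.*

**Proof:** For $v=(v_1,v_2)\in\mathbb R^2$ put $|v|=\max(|v_1|,|v_2|)$. Let $X_v$ be the Killing field on $Y_k$ generated by the element $(v_1\mathbf i,v_2\mathbf i,\mathbf i)$ of the Lie algebra of $G$. The field $X_0$ has no zeros. Hence there is an $\varepsilon_0>0$ such that $X_v$ has no zeros for $|v|\le\varepsilon_0$. For such $v$ let $\eta_v$ be the 1-form dual to $X_v/|X_v|$.

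Let $\mathcal F$ be the set of all $(v,y,U,V)$ such that $|v|\le\varepsilon_0$, $y\in Y_k$, and $U,V\in T_yY_k$ are orthonormal and perpendicular to $X_v$. This set is compact, and

$$
F(v,y,U,V)=\sec_{\hat g}(U,V)+\tfrac34\,d\eta_v(U,V)^2
$$

is a continuous function on it.

For vector fields $U,V$ perpendicular to $X_v$ we have $d\eta_v(U,V)=-\eta_v([U,V])$. So whenever a multiple of $X_v$ generates a free circle action, O'Neill's formula [ON] shows that the values of $F(v,\cdot)$ are the sectional curvatures of the quotient. In particular, $F(0,\cdot)$ takes its values in $[\delta_0,1]$.

The subset of $\mathcal F$ on which $F\notin(\delta_0-\kappa,1+\kappa)$ is compact, and its projection to $\mathbb R^2$ misses the origin. The projection therefore misses a square $|v|\le\varepsilon$ with $0<\varepsilon\le\varepsilon_0$. An admissible triple with $|a|,|b|\le\varepsilon|c|$ has $c\ne0$, and the action (2.1) is generated by $cX_v$ with $v=(a/c,b/c)$. ∎

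Take $\kappa=\delta_0/2$ and rescale. This gives the curvature statement of Theorem A with $\delta_k=\delta_0/3$. The maximal torus $\mathbb T^3\subset G$ acts with finite isotropy groups on the principal orbits. Hence the 2-torus $\mathbb T^3/\rho(\mathbb T)$ acts isometrically on the quotient with finite kernel. Together with Theorem 2.5, this proves Theorem A.

**Remark 3.3:** Since $\kappa$ is arbitrary, every pinching constant smaller than $\delta_0$ holds on $M_k(a,b,c)$ once $a/c$ and $b/c$ are small enough. The argument does not give an explicit value of $\varepsilon_k$.

## 4. The Topology of $Y_k$

We first compute the equivariant cohomology of $Y=Y_k$. The invariants of all the circle quotients will follow from it by naturality, as in Eschenburg's method for biquotients [E2]. Coefficients are integral unless indicated, and $Y_G$ denotes the Borel construction.

Let $t_1,t_2,t$ be the standard generators of $H^2(B\mathbb T^3)$. Then $H^*(BG)=\mathbb Z[t,A,B]$, where $A=t_1^2$ and $B=t_2^2$. With $\lambda p^2+\mu q^2=1$, put

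$$
\alpha=q^2(A-t^2)-p^2(B-t^2),\qquad w=\lambda(A-t^2)+\mu(B-t^2).\tag{4.1}
$$

Solving these equations gives

$$
A-t^2=p^2w+\mu\alpha,\qquad B-t^2=q^2w-\lambda\alpha.\tag{4.2}
$$

Thus $H^*(BG)=\mathbb Z[t,w,\alpha]$.

Let $K_-^0=\{(u,u,u)\}$ be the identity component of $K_-$, and let $v$ be a generator of $H^2(BC)$. On $BK_-^0$ the classes $A$ and $B$ both restrict to $t^2$. On $BC$ the classes $t,A,B$ restrict to $0,p^2v^2,q^2v^2$. Therefore

$$
(t,w,\alpha)\big|_{BK_-^0}=(t,0,0),\qquad (t,w,\alpha)\big|_{BC}=(0,v^2,0).\tag{4.3}
$$

**Proposition 4.4:** *The map $H^*(BG)\to H^*(Y_G)$ is onto, and its kernel is the ideal $(\alpha,\,8tw)$.*

**Proof:** All the groups involved are finitely generated in each degree. So it is enough to prove the statement with coefficients in $\mathbb Z[\frac12]$ and in the localization $\mathbb Z_{(2)}$. We use that $Y_G$ is the homotopy pushout of $BK_-\leftarrow BH\to BK_+$.

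First let $R=\mathbb Z[\frac12]$. The group $H$ has order $8$, and $K_-\cong K_-^0\times\mathbb Z_2$. A generator of $K_+/C\cong\mathbb Z_4$ acts on $C$ by inversion. Hence

$$
H^*(BH;R)=R,\qquad H^*(BK_-;R)=R[t],\qquad H^*(BK_+;R)=R[v^2].
$$

By Mayer–Vietoris, $H^*(Y_G;R)$ is the ring of pairs in $R[t]\times R[v^2]$ with equal constant terms. By (4.3) the ring $R[t,w,\alpha]$ maps onto it with kernel $(\alpha,tw)$.

Now let $R=\mathbb Z_{(2)}$. Project $G$ onto $G'=S^3\times\mathbb T$ by dropping the second factor. The images of the groups (1.3) are

$$
H'=\{(\pm u,u):u^4=1\},\qquad K'_-=\{(\pm u,u):u\in\mathbb T\},\qquad K'_+=\{(e^{\mathbf j\theta}u,u):u^4=1\}.
$$

This is the group diagram of a linear action on $S^5$. To see this, let $G'$ act on $\operatorname{Im}\mathbb H\otimes_{\mathbb R}\mathbb C$, where $S^3$ acts by conjugation on $\operatorname{Im}\mathbb H$ and $z\in\mathbb T$ multiplies $\mathbb C$ by $z^2$. Each orbit in the unit sphere contains exactly one of the points

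$$
\cos\phi\ \ \mathbf j\otimes1+\sin\phi\ \ \mathbf k\otimes\sqrt{-1},\qquad 0\le\phi\le\pi/4.
$$

For $\phi<\pi/4$ the complex bilinear square of this vector is nonzero, so an element $(h,z)$ fixing it has $z^2=\pm1$. Conjugation by $h$ must then multiply $\mathbf j$ by $z^2$, and for $\phi>0$ it must do the same to $\mathbf k$. So the isotropy group is $K'_+$ at $\phi=0$ and $H'$ for $0<\phi<\pi/4$. At $\phi=\pi/4$ the element $h$ must preserve the oriented plane spanned by $\mathbf j$ and $\mathbf k$. Thus $h\in\mathbb T$, and $h$ multiplies the vector by $h^{-2}$. The isotropy group there is $K'_-$.

The maps $H\to H'$ and $K_-\to K_-'$ are isomorphisms, and $K_+\to K'_+$ has kernel $\mathbb Z_p$. Since $p$ is odd, all three induce isomorphisms on the $R$-cohomology of classifying spaces. By Mayer–Vietoris and the five lemma, $H^*(Y_G;R)\cong H^*(S^5_{G'};R)$ as algebras over $H^*(BG';R)=R[t,A]$.

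The representation has weights $2t$ and $2t\pm2t_1$, so its Euler class is $8t(t^2-A)$. The Gysin sequence gives

$$
H^*(Y_G;R)=R[t,A]\big/\bigl(8t(t^2-A)\bigr).
$$

This ring has no torsion in degree $4$. The class $\alpha$ maps to zero rationally by the first part of the proof, so it maps to zero here. As $p$ is a unit in $R$, we have $H^*(BG;R)=R[t,A,\alpha]$. The kernel is therefore $(\alpha,8t(t^2-A))$, and by (4.2) this ideal equals $(\alpha,8tw)$. ∎

**Corollary 4.5:** *The group $H^i(Y)$ is $\mathbb Z$ for $i=0,3,5,8$ and zero otherwise. In the Serre spectral sequence of $Y\to Y_G\to BG$, suitable generators $y_3\in H^3(Y)$ and $y_5\in H^5(Y)$ satisfy*

$$
d_4y_3=\alpha,\qquad d_6y_5=8tw\ \bmod\ t\alpha.
$$

**Proof:** The sequence $\alpha,\,8tw$ is regular in $\mathbb Z[t,w,\alpha]$. By the Koszul resolution, $\operatorname{Tor}_{H^*(BG)}(H^*(Y_G),\mathbb Z)$ is free abelian on four generators, of total degrees $0,3,5,8$. This is the $E_2$-term of the Eilenberg–Moore spectral sequence converging to $H^*(Y)$. No two of these degrees are consecutive, so that spectral sequence collapses.

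Since $H^*(BG)$ is concentrated in even degrees, $y_3$ and $y_5$ are transgressive. Hence $d_4y_3$ generates the kernel of $H^4(BG)\to H^4(Y_G)$. Likewise $d_6y_5$ generates the kernel in degree $6$ modulo $t\,d_4y_3$. The formulas now follow from Proposition 4.4. ∎

**Lemma 4.6:** *The equivariant first Pontryagin class of $TY$ is $24t^2+4(p^2+q^2+1)w$.*

**Proof:** By Proposition 4.4 we have $H^4(Y_G)=\mathbb Zt^2\oplus\mathbb Zw$. By (4.3) the two coefficients can be read off at a fixed point of $K_-^0$ and at a fixed point of $C$.

At a point with isotropy group $K_\pm$, the tangent space is the sum of $\mathfrak g/\mathfrak k_\pm$ and the slice. The nonzero rotation weights of $K_-^0$ are $2,2$ on $\mathfrak g/\mathfrak k_-$ and $4$ on the slice. Those of $C$ are $2p,2q$ on $\mathfrak g/\mathfrak k_+$ and $2$ on the slice. The coefficients are the sums of the squares of these weights. ∎

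Thus every $Y_k$ has the cohomology of $SU(3)$. The next lemma shows that it need not have the homotopy type of $SU(3)$.

**Lemma 4.7:** *In $H^*(Y;\mathbb Z_2)$ we have $Sq^2y_3=(q/2)\,y_5$. Consequently $\pi_4(Y)\cong\mathbb Z_2$ if $4\mid q$, and $\pi_4(Y)=0$ otherwise.*

**Proof:** The central element $(1,-1,-1)\in H$ acts trivially on $Y$. So the action of $L=1\times S^3\times\mathbb T$ descends to $U(2)$. The map

$$
H^*(BU(2))=\mathbb Z[c_1,c_2]\longrightarrow H^*(BL)=\mathbb Z[t,B]
$$

is injective. It sends $c_1$ to $2t$ and $c_2$ to $t^2-B$.

The classes $y_3$ and $y_5$ are also transgressive in $Y\to Y_{U(2)}\to BU(2)$. Let $\alpha'$ and $\beta'$ represent their transgressions. The Borel fibration of $L$ is pulled back both from $BU(2)$ and from $BG$. Setting $A=0$ in Corollary 4.5, we find

$$
\alpha'=p^2c_2-(q/2)^2c_1^2.
$$

By (4.2), the class $p^2\beta'$ pulls back to $-8t^3$ modulo $t\alpha$. Hence $p^2\beta'+c_1^3$ is a rational multiple of $c_1\alpha'$. Since $\gcd(p,q)=1$, the class $c_1\alpha'$ is indivisible, and the multiple is an integer.

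Now reduce modulo $2$ and work in $\mathbb Z_2[c_1,c_2]/(\alpha')\cong\mathbb Z_2[c_1]$. There $c_2=(q/2)c_1^2$, and $y_5$ transgresses to $c_1^3\ne0$. Steenrod squares commute with transgression, so $Sq^2y_3$ transgresses to

$$
Sq^2\alpha'=c_1c_2=(q/2)\,c_1^3.
$$

This proves the first assertion.

By Lemma 1.7 and Corollary 4.5, $Y$ has the homotopy type of a complex $S^3\cup_fe^5\cup e^8$. So $\pi_4(Y)$ is the quotient of $\pi_4(S^3)\cong\mathbb Z_2$ by the class of $f$. That class is nonzero exactly when $Sq^2y_3\neq0$. ∎

## 5. The Topology of $M_k(a,b,c)$ and Comparison with Known Examples

Let $(a,b,c)$ be admissible and let $M=M_k(a,b,c)$. Since the action (2.1) is free, its Borel construction is homotopy equivalent to $M$. We obtain a homotopy fibration

$$
Y\longrightarrow M\longrightarrow B\mathbb T,\tag{5.1}
$$

which is the pullback of $Y\to Y_G\to BG$ under $B\rho$. If $x$ is the standard generator of $H^2(B\mathbb T)$, then $B\rho^*$ sends

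$$
t\mapsto cx,\qquad \alpha\mapsto\pm rx^2,\qquad w\mapsto ex^2.
$$

In particular, (4.2) gives

$$
p^2e\equiv a^2-c^2,\qquad q^2e\equiv b^2-c^2\pmod r.\tag{5.2}
$$

**Proof of Theorem B:** The integers $p$ and $b^2-c^2$ are odd and $q$ is even, so $r$ is odd and in particular nonzero. By Corollary 4.5, the spectral sequence of (5.1) has

$$
d_4y_3=\pm rx^2,\qquad d_6y_5=sx^3\in E_6^{6,0}=\mathbb Z_r\,x^3.
$$

The first formula gives (i).

The bundle $TY$ is $\mathbb T$-equivariantly the sum of the pullback of $TM$ and a trivial line bundle. So Lemma 4.6 gives

$$
p_1(M)=\bigl(24c^2+4(p^2+q^2+1)e\bigr)x^2,
$$

and (5.2) turns this into (ii).

For (iii), note that $M\to B\mathbb T=K(\mathbb Z,2)$ classifies a generator of $H^2(M)$. The fibration (5.1) is therefore determined by the homotopy type of $M$, up to replacing $x$ by $-x$. The generator $y_5$ is also determined up to sign. Hence so is the coefficient $s\in\mathbb Z_r$ of its transgression.

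Finally, $\pi_4(M)\cong\pi_4(Y)$, and $4\mid q$ exactly when $k\equiv0,3\pmod4$. So (iv) follows from Lemma 4.7. ∎

We apply this first to $Q_m=M_m(0,0,1)$, whose cohomology is known from [GWZ, EU]. Here $r=2m+1$ and $4p^2\equiv1\pmod r$. So $e\equiv-4$ by (5.2), and

$$
r(Q_m)=2m+1,\qquad s(Q_m)\equiv-32,\qquad p_1(Q_m)=0.\tag{5.3}
$$

By an *Eschenburg space* we mean any quotient $E$ of $SU(3)$ by a free circle action of the form

$$
z\cdot h=\operatorname{diag}(z^{m_1},z^{m_2},z^{m_3})\ h\ \operatorname{diag}(z^{l_1},z^{l_2},z^{l_3})^{-1},\qquad \textstyle\sum m_i=\sum l_i.
$$

We do not require $E$ to be positively curved. We have $\pi_4(E)=\pi_4(SU(3))=0$. Right translation identifies $TSU(3)$ equivariantly with $SU(3)\times\mathfrak{su}(3)$, where the circle acts on $\mathfrak{su}(3)$ with rotation weights $m_i-m_j$. This gives the well-known formula (see [CEZ])

$$
p_1(E)=\sum_{i<j}(m_i-m_j)^2\,x^2=\Bigl(3\sum m_i^2-\bigl(\sum m_i\bigr)^2\Bigr)x^2,\tag{5.4}
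$$

where $x$ generates $H^2(E)$.

**Proposition 5.5:** *Let $(a,b,c)$ be admissible. In each of the following cases $M_k(a,b,c)$ is not homotopy equivalent to any Eschenburg space:*

(i) *$4\mid q$;*

(ii) *$3\mid p$, $3\mid b$ and $3\nmid ac$;*

(iii) *$3\mid q$, $3\mid a$ and $3\nmid bc$.*

**Proof:** In case (i) we have $\pi_4(M)\ne0$.

In cases (ii) and (iii) the formula for $r$ shows that $3\mid r$. So $x^2$ is nonzero in $H^4(M;\mathbb Z_3)$. By (5.2) we have $e\equiv-1\pmod 3$, and Theorem B(ii) gives

$$
p_1(M)\equiv4(1+4-1)\,x^2\equiv x^2\pmod3.
$$

By Wu's theorem, the reduction modulo $3$ of the first Pontryagin class of a closed oriented manifold is a homotopy invariant [MS, §19]. A homotopy equivalence also preserves $x^2$, since it preserves $x$ up to sign. But (5.4) shows that $p_1(E)$ is congruent to $0$ or $-x^2$ modulo $3$. ∎

Next we fix $k,a,b$ and let $c$ vary. Put

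$$
n=p^2-q^2=\pm(2k+1),\qquad D=q^2a^2-p^2b^2,\qquad I(k,a,b)=\frac{D\,(a^2-b^2)^2}{n^3}\in\mathbb Q.
$$

Then $r=|nc^2+D|$. Subtracting the congruences (5.2) gives $ne\equiv a^2-b^2$. It follows that

$$
ns\equiv8c\,(a^2-b^2),\qquad n^3s^2\equiv-64\,D\,(a^2-b^2)^2\pmod r.\tag{5.6}
$$

**Proposition 5.7:** (i) *For fixed $k,a,b$, only finitely many of the manifolds $M_k(a,b,c)$ are homotopy equivalent to some $Q_m$.*

(ii) *If $I(k,a,b)\ne I(k',a',b')$, then the families $\{M_k(a,b,c)\}_c$ and $\{M_{k'}(a',b',c')\}_{c'}$ have only finitely many homotopy types in common.*

**Proof:** Suppose that $M_k(a,b,c)$ is homotopy equivalent to $Q_m$. Then $s\equiv\pm32\pmod r$ by Theorem B(iii) and (5.3). As $r$ is odd, (5.6) shows that $r$ divides one of the two integers $c(a^2-b^2)\pm4n$. For large $|c|$ both are nonzero. They grow at most linearly in $c$, whereas $r$ grows quadratically. This proves (i).

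For (ii), a common homotopy type has the same $r$, and the same $s^2$ modulo $r$, in both families. By (5.6), $r$ then divides the fixed nonzero integer

$$
n'^3D\,(a^2-b^2)^2-n^3D'\,(a'^2-b'^2)^2.
$$

This bounds $r$, and hence $|c|$. ∎

**Proof of Theorem C:** The condition $k\not\equiv1,10\pmod{12}$ says that $pq=k(k+1)$ is divisible by $3$ or by $4$. If $4\mid q$ or $3\mid p$, take the triples $(1,0,c)$ with $c>0$ and $\gcd(c,3q)=1$. In the remaining case $3\mid q$, and we take the triples $(0,1,c)$ with $c>0$ even and $\gcd(c,3p)=1$. All these triples are admissible, and by Proposition 5.5 none of the quotients is homotopy equivalent to an Eschenburg space.

Now discard finitely many values of $c$. The remaining quotients are $\delta_k$-pinched by Theorem A, and none is homotopy equivalent to any $Q_m$ by Proposition 5.7(i). Their homotopy types are distinct because $r=|nc^2+D|$ is strictly increasing for large $c$.

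Finally, $I(k,1,0)=q^2/n^3$ and $I(k,0,1)=-p^2/n^3$. Both have denominator $(2k+1)^3$ in lowest terms. So Proposition 5.7(ii) applies to the sequences belonging to any two different values of $k$. ∎

**Remark 5.8:** For $k=1$ the manifold $Q_1$ is an Aloff–Wallach space, so $Y_1\cong SU(3)$. The formulas of Theorem B then agree with those for the Eschenburg space with weights $(2a,-2a,0)$ and $(c+b,c-b,-2c)$. For the other values $k\equiv1,10\pmod{12}$, Theorem A and Proposition 5.7 still give infinitely many uniformly pinched homotopy types different from all the $Q_m$. We have not decided whether these are homotopy types of Eschenburg spaces.

**Remark 5.9:** It is asked in [GWZ] whether a manifold $Q_k$ other than $Q_1$ can be diffeomorphic to an Eschenburg space. Proposition 5.5(i), applied to $(0,0,1)$, shows that for $k\equiv0,3\pmod4$ it is not even homotopy equivalent to one.
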